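# Non-vanishing determinants and black-box noncommutative rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in deterministic polynomial time, hitting sets for the noncommutative rank of linear matrices over every field. This settles the black-box noncommutative Edmonds problem posed by Garg, Gurvits, Oliveira and Wigderson. Over $\mathbb Q$, a single tuple of integer matrices suffices, regardless of the size of the coefficients. The tuple lies in a cyclic division algebra defined by an inert prime, as in the space-time codes of Elia, Kumar, Pawar, Kumar and Lu. As a consequence, noncommutative rational formulas have polynomial-time black-box identity tests. The proof also gives explicit dimension expanders with the optimal expansion coefficient.

## 1. Introduction

### 1.1 The problem

A *linear matrix* over a field $F$ is
$$L=A_0+A_1x_1+\dots+A_mx_m,\qquad A_i\in F^{a\times c},$$
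where the variables do not commute. Its *noncommutative rank* $\operatorname{ncrk}L$ is its rank over the free skew field. For a tuple $X$ of $d\times d$ matrices, put
$$L(X)=A_0\otimes I_d+\sum_{i=1}^m A_i\otimes X_i .$$

We use two standard facts.

**(F1)** [FR, Theorem 1] We have $\operatorname{ncrk}L=\min_{V\le F^c}\big(c-\dim V+\dim\sum_{i=0}^mA_iV\big)$.

**(F2)** The noncommutative rank does not change when $F$ is extended. Indeed, it is the supremum over $d$ of $\frac1d\operatorname{rank}L(X)$, where $X$ consists of $d\times d$ matrices of indeterminates [IQS1].

By (F1), every tuple $X$ over an extension of $F$ satisfies
$$\operatorname{rank}L(X)\le d\cdot\operatorname{ncrk}L. \tag{1}$$
We call $X$ **exact for $L$** if equality holds.

The black-box problem asks for a list of tuples, computed from $m$ and $n$ alone in polynomial time, such that every $n\times n$ linear matrix of noncommutative rank $n$ is invertible at some tuple in the list.

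### 1.2 Previous results

**When $L$ is given.** The noncommutative rank can be computed in deterministic polynomial time [GGOW, IQS2]. In 2026, Chatterjee, Ghosh, Gurjar, Raj and Thierauf placed this computation in NC [CGGRT].

**Black-box noncommutative rank.** Over a large field, random matrices of size $n-1$ suffice [DM]. The deterministic problem was raised in [GGOW]. Arvind, Chatterjee and Mukhopadhyay [ACM] describe it as a central open problem for which no subexponential algorithm is known. Quasipolynomial hitting sets were known for coefficients of rank one [GT] and for skew-symmetric coefficients of rank two [GOR].

**Black-box rational identity testing.** This problem reduces to the previous one [HW]. A quasipolynomial hitting set is given in [ACM]. In 2026, polynomial-size constructions were found for division-free formulas [OAI] and for algebraic branching programs ([Lu]; see also [HD]). Lu's theorem requires zero or large characteristic. His method also covers rational formulas defined at a known base point, and he lists [ACM] as the bound for general rational formulas.

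**Dimension expanders.** Explicit constructions with small expansion coefficient are known in characteristic zero [LZ] and over all fields [BY]. Over large fields, [FG] achieves expansion about the square root of the degree. Lossless expanders over finite fields of linear size are constructed in [GRX]. Reineke [Re] proved non-constructively that the optimal coefficient for $m$ matrices over an algebraically closed field is
$$\varepsilon_m=\tfrac12\big(m+1-\sqrt{m^2-2m+5}\big).$$
Jezernik and Reineke [JR] showed that random tuples over finite fields approach this value.

### 1.3 New results

All constructions are deterministic. In Theorems 1 and 2, "polynomial time" means time polynomial in $m$ and $n$.

**Theorem 1 (one point over $\mathbb Q$).** Given $m,n\ge1$, one can construct in polynomial time a tuple $X\in M_d(\mathbb Z)^m$, with $d\le 4m^2n^4$ and entries of absolute value $(2mn)^{O(1)}$, such that
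$$\operatorname{rank}L(X)=d\cdot\operatorname{ncrk}L$$
for every linear matrix $L$ over $\mathbb Q$ in $m$ variables with $\operatorname{ncrk}L\le n$.

In particular, $|\det L(X)|\ge1$ for every $n\times n$ integer linear matrix of full noncommutative rank.

No single tuple works over $\mathbb C$: take $L=x_1-\lambda$, where $\lambda$ is an eigenvalue of $X_1$. A polynomial-size list does work.

**Theorem 2 (all fields).** Let $m,n\ge1$.

(a) One can construct in polynomial time a list of tuples of square integer matrices with the following property. For every field $F$ and every linear matrix $L$ over $F$ in $m$ variables with $\operatorname{ncrk}L\le n$, some tuple in the list is exact for $L$.

(b) For each fixed finite field $F$, one can construct in polynomial time a single tuple over $F$ that is exact for all such $L$ over $F$.

A *rational formula* has variables and constants at its leaves, and gates $+$, $\times$ and $(\cdot)^{-1}$. Its size is its number of nodes. It is *correct* if it never inverts the zero element of the free skew field.

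**Corollary 3 (rational identity testing).** Over $\mathbb Q$ or a fixed finite field, one can construct in time $\mathrm{poly}(m,s)$ a single tuple $X$ with the following property. Every correct formula $\Psi$ in $m$ variables of size at most $s$ is defined at $X$. The matrix $\Psi(X)$ is invertible if $\Psi\ne0$, and is zero otherwise.

Over an arbitrary field, a list constructible in time $\mathrm{poly}(m,s)$ contains such a tuple for each $\Psi$.

**Theorem 4 (optimal dimension expanders).** Let $m\ge2$, and let $\gamma\in F^*$ have multiplicative order at least $2(m+1)N$. In characteristic zero one can take $\gamma=2$. Let $G_1,\dots,G_m\in M_N(F)$ be the explicit matrices of Section 2. For a subspace $W\le F^N$, put
$$w=\dim W,\qquad v=\dim(W+G_1W+\dots+G_mW).$$

(a) If $w\le N/2$, then $v\ge(1+\varepsilon_m)w$.

(b) If $0<\eta\le1$ and $w\le \eta N/(2m+2)$, then $v\ge(m-\eta)w$.

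To my knowledge, these are the first explicit expanders that attain $\varepsilon_m$, and the first explicit lossless ones over $\mathbb R$ or $\mathbb C$. Unlike Theorem 2, Theorem 4 does not cover finite fields of constant size.

### 1.4 Method and credit

Elia, Kumar, Pawar, Kumar and Lu [EKPKL] construct space-time codes that are fixed before the channel is known. They use an inert prime in a cyclic extension to obtain an explicit division algebra of any degree. Nonzero differences of codewords then have full rank and nonzero integral determinant. Their construction builds on [BR] and [KR].

Here the unknown linear matrix takes the place of the channel. If $Y$ lies in a division algebra of degree $N$ whose centre contains the coefficients of $L$, then $\operatorname{rank}L(Y)$ is a multiple of $N$. A tuple that falls short of (1) by less than $N$ is therefore exact. The proof has three steps.

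1. We construct an explicit tuple $G$ with very strong dimension expansion.
2. We show that this expansion limits the shortfall in (1) to $mn^2$.
3. We lift $G$ into the division algebra through a *split* prime. Lifting preserves expansion, and the *inert* prime then forces exactness.

Rounding ranks with cyclic division algebras is due to Ivanyos, Qiao and Subrahmanyam [IQS1], in the white-box setting. Hitting sets inside division algebras appear in [ACM].

Step 1 uses the folded Wronskian of Guruswami and Kopparty [GK]. The root count is modelled on the Plücker formula as used by Eisenbud and Harris [EH]. Folded Wronskians were applied to noncommutative rank in [CGGRT], and the approximate bound in Step 2 is in the same spirit. The results claimed as new are those of Section 1.3.

## 2. An explicit expanding tuple

Let $m,N\ge1$, and let $\gamma\in F^*$ have order at least $2(m+1)N$, possibly infinite. Write $\mathcal P_h$ for the space of polynomials in $F[y]$ of degree less than $h$. Identify $\mathcal P_N$ with $F^N$ using the basis $1,y,\dots,y^{N-1}$.

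For $0\le i\le m$, define
$$P_i(y)=\prod_{a=0}^{N-1}\big(y-\gamma^{2iN+a}\big),\qquad T_if=y^Nf \bmod P_i\quad(f\in\mathcal P_N).$$
Thus $T_i$ is the $N$-th power of the companion matrix of $P_i$. It is invertible because $P_i(0)\neq0$. Put
$$G_i=T_0^{-1}T_i,$$
so that $G_0=I$.

**Proposition 5.** Let $1\le h\le N$, let $W\le\mathcal P_h$ have dimension $w$, and let $v=\dim\sum_{i=0}^mG_iW$. Then
$$\big((m+1)w-v\big)(N-v)\le w(h-w). \tag{2}$$

*Proof.* We may assume that $w\ge1$ and $v<N$. The space $W'=\sum_iT_iW\le\mathcal P_N$ has dimension $v$. Put
$$U=W'\oplus y^NW,\qquad u=\dim U=v+w.$$
For a basis $f_1,\dots,f_u$ of $U$, let
$$\Omega(y)=\det\big(f_j(\gamma^ay)\big)_{0\le a<u,\ 1\le j\le u}.$$
Changing the basis multiplies $\Omega$ by a nonzero constant. We bound the number of nonzero roots of $\Omega$, counted with multiplicity, from both sides.

*Upper bound.* Choose bases of $W'$ and $y^NW$ whose elements have distinct degrees $e_1,\dots,e_u$. These degrees are less than $2N$, so the elements $\gamma^{e_j}$ are distinct. The coefficient of $y^{\sum e_j}$ in $\Omega$ is a nonzero multiple of the Vandermonde determinant $\det(\gamma^{ae_j})$. Hence $\Omega\ne0$, and
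$$\deg\Omega=\sum_je_j\le\sum_{j=1}^v(N-j)+\sum_{j=1}^w(N+h-j).$$
Choosing instead bases with distinct orders of vanishing at $0$ gives
$$\operatorname{ord}_0\Omega\ge\sum_{j=1}^v(j-1)+\sum_{j=1}^w(N+j-1).$$
Subtracting, we find that $\Omega$ has at most $v(N-v)+w(h-w)$ nonzero roots.

*Lower bound.* Fix $i$. The polynomials $y^Nf-T_if$, for $f\in W$, form a $w$-dimensional subspace of $U$. All of them are divisible by $P_i$. Choose a basis of $U$ whose first $w$ elements span this subspace.

For $t\in\mathbb Z$, let
$$\rho_t=\#\{a: 0\le a<u,\ 0\le a+t<N\}.$$
At $y=\gamma^{2iN+t}$, the first $w$ columns of the matrix defining $\Omega$ vanish in $\rho_t$ common rows. They therefore have rank at most $u-\rho_t$. There are $v$ other columns, so the matrix has corank at least $\rho_t-v$.

If a square polynomial matrix has corank $\kappa$ at $y_0$, its determinant vanishes there to order at least $\kappa$. Indeed, constant column operations make $\kappa$ columns divisible by $y-y_0$. Thus $\Omega$ vanishes at $\gamma^{2iN+t}$ to order at least
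$$(\rho_t-v)_+=\big(\min(w,N-v-t)-\max(0,-t)\big)_+ .$$
The right side counts the integer pairs $(\alpha,\beta)$ with
$$0\le\alpha<w,\qquad 0\le\beta<N-v,\qquad \beta-\alpha=t.$$
It is therefore zero unless $|t|<N$, and its sum over $t$ is $w(N-v)$.

By the assumption on $\gamma$, the points $\gamma^{2iN+t}$ with $0\le i\le m$ and $|t|<N$ are distinct. Hence
$$(m+1)w(N-v)\le v(N-v)+w(h-w),$$
which is (2). ∎

**Proof of Theorem 4.** Assume $w\geq1$, and apply (2) with $h=N$.

(a) Write $v=(1+\varepsilon)w$, where $0\le\varepsilon\le m$. Dividing (2) by $w(N-w)$ gives
$$(m-\varepsilon)\Big(1-\frac{\varepsilon w}{N-w}\Big)\le1.$$
Since $w\le N-w$, it follows that $(m-\varepsilon)(1-\varepsilon)\le1$. So $\varepsilon$ is at least the smaller root of $x^2-(m+1)x+(m-1)$, which is $\varepsilon_m$.

(b) Here $v\le(m+1)w\le\eta N/2$. Thus (2) gives
$$(m+1)w-v\le \frac{w}{1-\eta/2}\le(1+\eta)w. \qquad ∎$$

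## 3. Expansion gives almost exact rank

From now on, $N>mn^2$ and $h=N-mn$. We regard $K^h$ as the span of the first $h$ coordinate vectors of $K^N$.

Call a tuple $Y\in M_N(K)^m$ **good over $K$** if
$$\dim(W+Y_1W+\dots+Y_mW)>m\dim W$$
for every subspace $W\le K^h$ with $1\le\dim W\le n$. We write $Y_0=I$. Multiplying the $Y_i$ by nonzero scalars preserves goodness.

**Lemma 6.** The tuple $(G_1,\dots,G_m)$ of Section 2 is good.

*Proof.* Suppose that $1\le w\le n$ and $v\le mw$. Then $(m+1)w-v\ge w$ and $N-v\ge h$. The left side of (2) is then at least $wh$, which exceeds $w(h-w)$. ∎

**Lemma 7.** Let $Y$ be good over $K$. Let $L$ be a linear matrix over a subfield of $K$, with $r=\operatorname{ncrk}L\le n$. Then
$$\operatorname{rank}L(Y)\ge rh>(r-1)N.$$

*Proof.* The second inequality holds because $rmn\le mn^2<N$.

For the first, assume $r\geq1$, and replace $L$ by an $r\times r$ submatrix that is invertible over the free skew field. By (F1) and (F2),
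$$\dim\sum_{i=0}^mA_iV\ge\dim V\qquad\text{for all }V\le K^r. \tag{3}$$
It suffices to show that $L(Y)$ is injective on $K^r\otimes K^h$.

Suppose that a nonzero tensor in this space lies in the kernel. Write it as $\sum_{j=1}^wa_j\otimes b_j$, where the $a_j\in K^r$ are linearly independent and so are the $b_j\in K^h$. Then $1\le w\le r\le n$.

Let $A$ be the matrix with columns $A_ia_j$, and let $B$ be the matrix with columns $Y_ib_j$. In both, the columns are indexed by the $(m+1)w$ pairs $(i,j)$. The kernel equation says that $AB^{\mathsf T}=0$, so
$$\operatorname{rank}A+\operatorname{rank}B\le(m+1)w.$$
But $\operatorname{rank}A\ge w$ by (3), and $\operatorname{rank}B>mw$ by goodness. This is a contradiction. ∎

The next lemma lets us verify goodness modulo a prime. We never reduce $L$ modulo that prime, which is why Theorem 1 needs no bound on the coefficients of $L$.

**Lemma 8.** Let $\mathcal O$ be a discrete valuation ring with fraction field $K$. If $Y\in M_N(\mathcal O)^m$ reduces to a good tuple over the residue field, then $Y$ is good over $K$.

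*Proof.* Let $W\le K^h$ have dimension $w$, with $1\le w\le n$. The quotient $\mathcal O^h/(W\cap\mathcal O^h)$ is torsion-free, so $W\cap\mathcal O^h$ is a direct summand of $\mathcal O^h$. Hence $W$ has a basis $b_1,\dots,b_w\in\mathcal O^h$ whose reductions are linearly independent.

The matrix with columns $Y_ib_j$ has rank greater than $mw$ after reduction. It therefore has rank greater than $mw$ over $K$. ∎

## 4. An inert prime makes the rank exact

We now state the division algebra construction of [EKPKL] in a form that covers both number fields and function fields.

Let $R$ be a commutative Noetherian domain with fraction field $K$. Let $\sigma$ be an automorphism of $R$ of order $N$. Let $\pi\in R$ be a nonzero element such that $\sigma(\pi)=\pi$ and $\pi R$ is a prime ideal.

For $a_0,\dots,a_{N-1}\in K$, put
$$\lambda(a_0,\dots,a_{N-1})=\begin{pmatrix}
a_0&\pi\sigma(a_{N-1})&\cdots&\pi\sigma^{N-1}(a_1)\\
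a_1&\sigma(a_0)&\cdots&\pi\sigma^{N-1}(a_2)\\
\vdots&\vdots&\ddots&\vdots\\
a_{N-1}&\sigma(a_{N-2})&\cdots&\sigma^{N-1}(a_0)
\end{pmatrix}.$$
Index rows and columns from $0$. The entry in row $(j+k)\bmod N$ and column $k$ is
$$\sigma^k(a_j)\ \text{ if } j+k<N,\qquad \pi\sigma^k(a_j)\ \text{ if } j+k\ge N. \tag{4}$$
Let $D$ be the set of all these matrices, and let $\Lambda\subset D$ consist of those with all $a_j\in R$. Note that $D$ contains $cI$ for every $c$ in the fixed field $K^\sigma$.

**Lemma 9.** $D$ is a division ring. Every block matrix with blocks in $D$ has rank over $K$ divisible by $N$.

*Proof.* Let $\delta(a)=\operatorname{diag}(a,\sigma a,\dots,\sigma^{N-1}a)$ and $\Pi=\lambda(0,1,0,\dots,0)$. Then
$$\lambda(a_0,\dots,a_{N-1})=\sum_j\Pi^j\delta(a_j),\qquad \delta(a)\Pi=\Pi\,\delta(\sigma a),\qquad \Pi^N=\pi I.$$
So $\Lambda$ and $D$ are rings. The set $\Pi\Lambda=\Lambda\Pi$ is the ideal of $\Lambda$ defined by $\pi\mid a_0$. The quotient by this ideal is $R/\pi R$, which is a domain.

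By Krull's intersection theorem, $\bigcap_k\pi^kR=0$, and hence $\bigcap_k\Pi^k\Lambda=0$. Any two nonzero elements of $\Lambda$ can therefore be written as $\Pi^k\alpha$ and $\beta\Pi^l$, with $\alpha,\beta\in\Lambda\setminus\Pi\Lambda$. The product $\alpha\beta$ is nonzero in the quotient, and $\Pi$ is an invertible matrix. So $\Pi^k\alpha\beta\Pi^l\ne0$, and $\Lambda$ has no zero divisors.

Every element of $K$ can be written with a $\sigma$-invariant denominator, by multiplying a denominator by its conjugates. So every element of $D$ is a scalar multiple of an element of $\Lambda$, and $D$ has no zero divisors. Since $D$ has finite dimension $N^2$ over $K^\sigma$, it is a division ring.

Gaussian elimination over $D$ brings any matrix over $D$ to a form with some identity blocks on the diagonal and zeros elsewhere. These operations are invertible over $K$, so they preserve the rank over $K$. ∎

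## 5. Proof of Theorem 1

**Choice of primes.** By Bertrand's postulate, there is a prime $p\ge3$ such that $N=p-1$ satisfies $mn^2<N\le2mn^2$. Let

- $q$ be the least prime that is a primitive root modulo $p$;
- $\ell$ be the least prime congruent to $1$ modulo $2(m+1)p$.

Linnik's theorem states that the least prime in a reduced residue class modulo $k$ is $k^{O(1)}$. Thus $q,\ell\le(2mn)^{O(1)}$, and all three primes can be found by exhaustive search. Also $q\ne\ell$, because $q\not\equiv1\pmod p$.

**The inert prime.** Let $\zeta$ be a primitive $p$-th root of unity. Put
$$R=\mathbb Z[\zeta],\qquad \sigma(\zeta)=\zeta^q,\qquad \pi=q.$$
Since $q$ is a primitive root, $\sigma$ has order $N$ and the cyclotomic polynomial $\Phi_p$ is irreducible modulo $q$. So $qR$ is prime. Section 4 applies with $K=\mathbb Q(\zeta)$ and $K^\sigma=\mathbb Q$.

**The split prime.** Find a generator $\gamma$ of $\mathbb F_\ell^*$ by exhaustive search. Its order is at least $2(m+1)N$. Lemma 6 then gives a good tuple $G$ over $\mathbb F_\ell$.

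Let $\xi=\gamma^{(\ell-1)/p}$, and let $\varphi:R\to\mathbb F_\ell$ be the homomorphism with $\varphi(\zeta)=\xi$. For $a=\sum_{l=0}^{N-1}c_l\zeta^l$, we have
$$\varphi(\sigma^ka)=\sum_{l=0}^{N-1}c_l\big(\xi^{q^k}\big)^l .$$
The $N$ points $\xi^{q^k}$, for $0\le k<N$, are distinct. By interpolation, we can prescribe the $N$ values $\varphi(\sigma^ka)$ arbitrarily, using integers $0\le c_l<\ell$.

Since $\varphi(q)\ne0$, formula (4) now lets us compute elements $a_{ij}\in R$ such that
$$Y_i=\lambda(a_{i0},\dots,a_{i,N-1})\quad\text{satisfies}\quad\varphi(Y_i)=G_i\qquad(1\le i\le m).$$
The localization of $R$ at $\ker\varphi$ is a discrete valuation ring with residue field $\mathbb F_\ell$. By Lemma 8, $Y$ is good over $K$.

**Exactness.** Let $L$ be a linear matrix over $\mathbb Q$ with $r=\operatorname{ncrk}L\le n$. Lemma 7 and (1) give
$$(r-1)N<\operatorname{rank}L(Y)\le rN.$$
The blocks of $L(Y)$ lie in $D$, so its rank is divisible by $N$ by Lemma 9. Hence the rank is $rN$.

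**Integer matrices.** Let $C$ be the $N\times N$ companion matrix of $\Phi_p$. Obtain $X_i$ from $Y_i$ by substituting $C$ for $\zeta$ in every entry. Then $X_i$ is an integer matrix of size $d=N^2\le4m^2n^4$.

Diagonalizing $C$ over $K$ shows that $L(X)$ is equivalent to the direct sum of the $N$ Galois conjugates of $L(Y)$. Its rank is therefore $rN^2=rd$.

All powers of $C$ have entries in $\{0,\pm1\}$, so the entries of $X_i$ have absolute value at most $Nq\ell$. Every step takes polynomial time. ∎

## 6. Proof of Theorem 2

We first construct a one-parameter family of tuples.

**Proposition 10.** Let $b\in\{2,3\}$. One can construct in polynomial time a tuple $X(\tau)\in M_d(\mathbb Z[\tau])^m$, with $d$ and all degrees polynomially bounded, that has the following property. If $\operatorname{char}F\ne b$ and $L$ is a linear matrix over $F$ with $\operatorname{ncrk}L\le n$, then $X(\tau)$ is exact for $L$ over $F(\tau)$.

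*Proof.* Let $N$ be the least power of $b$ greater than $mn^2$. Let $M$ be the least power of $b$ with $M\ge2(m+1)N$. Let $\zeta\in\mathbb C$ be a primitive $M$-th root of unity, and put $\omega=\zeta^{M/N}$.

Form the tuple $G$ of Section 2 with $\gamma=\zeta$. Its entries lie in $\mathbb Z[\zeta]$, because $P_0(0)$ is a unit. Each entry of the companion matrices and of their inverses is a sum of at most $2^N$ terms $\pm\zeta^j$. Each $G_i$ is a product of $2N$ such matrices. So $G$ has polynomial bit length and is computable in polynomial time.

Define polynomials in a new variable $z$ by
$$a_{ij}(z)=\sum_{l=0}^{N-1}\Big(\sum_{k=0}^{N-1}\omega^{-kl}\,(G_i)_{(j+k)\bmod N,\;k}\Big)z^l .$$
Fourier inversion gives $a_{ij}(\omega^k)=N\,(G_i)_{(j+k)\bmod N,\,k}$. Let $t$ be another variable, and put
$$Y_i(z,t)=\lambda(a_{i0},\dots,a_{i,N-1}),$$
where $\sigma(z)=\omega z$, $\sigma$ fixes $t$ and the constants, and $\pi=t$. By (4),
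$$Y_i(1,1)=NG_i.$$

Now fix $F$ and $L$, and put $r=\operatorname{ncrk}L$. Let $E$ be an algebraic closure of $F$, and let $\psi:\mathbb Z[\zeta]\to E$ be any ring homomorphism. Since $\operatorname{char}F\ne b$, the element $\psi(\zeta)$ has order exactly $M$, and $N\neq0$ in $E$. By Lemma 6, the tuple $\psi(Y)(1,1)$ is good over $E$.

Specialization cannot increase rank. Lemma 7 and (1) therefore give
$$(r-1)N<\operatorname{rank}_{E(z,t)}L\big(\psi(Y)\big)\le rN.$$
Apply Lemma 9 with $R=E[z,t]$, $\sigma(z)=\psi(\omega)z$ and $\pi=t$. The coefficients of $L$ are fixed by $\sigma$, so the blocks of $L(\psi(Y))$ lie in $D$. Hence the rank is $rN$.

A nonzero minor of order $rN$ has degree at most $nN$ in $t$. It therefore stays nonzero under the substitution
$$t=\tau,\qquad z=\tau^{nN+1}.$$
Make this substitution in $Y$, and replace $\zeta$ by the companion matrix of $\Phi_M$. This defines $X(\tau)$. Its matrices have size $d=N\deg\Phi_M$, and their entries have degree at most $nN^2$.

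The polynomial $\Phi_M$ is separable over $E$. So $L(X(\tau))$ is equivalent over $E(\tau)$ to the direct sum of the matrices $L\big(\psi(Y)(\tau^{nN+1},\tau)\big)$, taken over all $\deg\Phi_M$ homomorphisms $\psi$. Each summand has rank $rN$, so the total rank is $rd$. ∎

**Specializing $\tau$.** Put $\Delta=n^2N^2d$. For $F$ and $L$ as in the proposition, $L(X(\tau))$ has a nonzero minor $\mu\in F[\tau]$ of order $rd$ and degree at most $\Delta$.

Let $g\in F[\tau]$ be monic, nonconstant and coprime to $\mu$, with companion matrix $C_g$. We claim that $X(C_g)$ is exact for $L$. Triangularizing $C_g$ over $E$ makes $L(X(C_g))$ block triangular. Its diagonal blocks are $L(X(\theta))$, where $\theta$ runs through the roots of $g$. Each has rank at least $rd$, because $\mu(\theta)\ne0$. The total rank is thus at least $rd\deg g$, and (1) gives equality.

**Part (a).** Among any $\Delta+1$ pairwise coprime nonconstant polynomials, at least one is coprime to $\mu$. Put the tuples $X(C_g)$ in the list for the following polynomials $g$:

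- The polynomials $\tau-c$, for $c=0,\dots,\Delta$. These cover characteristic zero and characteristic greater than $\Delta$.
- For each prime $p\le\Delta$, monic integer lifts of the first $\Delta+1$ monic irreducible polynomials over $\mathbb F_p$, in order of degree. These cover characteristic $p$.

There are at least $p^j/(2j)$ monic irreducible polynomials of degree $j$ over $\mathbb F_p$. Exhaustive search therefore finds the required ones in time $\Delta^{O(1)}$. The union of the lists for $b=2$ and $b=3$ covers every field.

**Part (b).** Let $F=\mathbb F_{p^e}$, and choose $b\in\{2,3\}$ with $b\ne p$. Shoup's deterministic algorithm [Sh] constructs an irreducible polynomial of a given degree over $\mathbb F_p$ in time polynomial in $p$ and the degree. Use it to find a monic irreducible $g$ of degree $e\Delta+1$.

Every irreducible factor of $g$ over $F$ has degree greater than $\Delta$. So $g$ is coprime to $\mu$ for every $L$, and the single tuple $X(C_g)$ works. ∎

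## 7. Proof of Corollary 3

We use the standard linearization of formulas (see [HW]). To each subformula $\Theta$ of $\Psi$ we attach a square linear matrix $L_\Theta$, a constant row $\alpha_\Theta$ and a constant column $\beta_\Theta$. Given these, put
$$B_\Theta=\begin{pmatrix}L_\Theta&\beta_\Theta\\-\alpha_\Theta&0\end{pmatrix}.$$
The triples are defined recursively.

- For a leaf $x$, take $L=\begin{pmatrix}1&-x\\0&1\end{pmatrix}$, $\alpha=(1,0)$ and $\beta=(0,1)^{\mathsf T}$.
- For $\Theta_1+\Theta_2$, take $L=L_1\oplus L_2$, $\alpha=(\alpha_1,\alpha_2)$ and $\beta=\binom{\beta_1}{\beta_2}$.
- For $\Theta_1\Theta_2$, take $L=\begin{pmatrix}L_1&-\beta_1\alpha_2\\0&L_2\end{pmatrix}$, $\alpha=(\alpha_1,0)$ and $\beta=\binom{0}{\beta_2}$.
- For $\Theta_1^{-1}$, take $L=B_{\Theta_1}$, and let $\alpha$ and $\beta$ be the last unit row and column.

The size $k_\Theta$ of $L_\Theta$ is at most $2s$. By induction and block inversion, wherever $\Theta$ is defined, $L_\Theta$ is invertible and $\Theta=\alpha_\Theta L_\Theta^{-1}\beta_\Theta$. This holds both in the free skew field and at matrix tuples.

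The Schur complement of $L_\Theta$ in $B_\Theta$ is therefore $\Theta$. If $\Theta$ is defined at a tuple $X$ of $d\times d$ matrices, then
$$\operatorname{ncrk}B_\Theta=k_\Theta+\mathbf 1_{\Theta\ne0},\qquad \operatorname{rank}B_\Theta(X)=dk_\Theta+\operatorname{rank}\Theta(X).$$

Suppose that $X$ is exact for every $B_\Theta$. Whenever $\Theta$ is defined at $X$, these equations show that $\Theta(X)$ is invertible if $\Theta\ne0$, and is zero otherwise. Since $\Psi$ is correct, induction from the leaves shows that every inverse gate receives an invertible matrix. So $\Psi$ is defined at $X$, and $\Psi(X)$ is as claimed.

For a single point, apply Theorem 1 or Theorem 2(b) with $n=2s+1$.

For an arbitrary field, apply Theorem 2(a) with $n=s(2s+1)$ to the linear matrix $\bigoplus_\Theta B_\Theta$. By (1), a tuple that is exact for a direct sum is exact for each summand. ∎

## References

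[ACM] V. Arvind, A. Chatterjee, P. Mukhopadhyay. Black-box identity testing of noncommutative rational formulas in deterministic quasipolynomial time. STOC 2024; arXiv:2309.15647.

[BR] J.-C. Belfiore, G. Rekaya. Quaternionic lattices for space-time coding. IEEE Information Theory Workshop, 2003.

[BY] J. Bourgain, A. Yehudayoff. Expansion in $SL_2(\mathbb R)$ and monotone expanders. *Geom. Funct. Anal.* 23 (2013).

[CGGRT] A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.

[DM] H. Derksen, V. Makam. Polynomial degree bounds for matrix semi-invariants. *Adv. Math.* 310 (2017).

[EH] D. Eisenbud, J. Harris. Divisors on general curves and cuspidal rational curves. *Invent. Math.* 74 (1983).

[EKPKL] P. Elia, K. R. Kumar, S. A. Pawar, P. V. Kumar, H.-F. Lu. Explicit space-time codes achieving the diversity-multiplexing gain tradeoff. *IEEE Trans. Inform. Theory* 52 (2006).

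[FG] M. Forbes, V. Guruswami. Dimension expanders via rank condensers. RANDOM 2015.

[FR] M. Fortin, C. Reutenauer. Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank. *Sém. Lothar. Combin.* 52 (2004).

[GGOW] A. Garg, L. Gurvits, R. Oliveira, A. Wigderson. A deterministic polynomial time algorithm for non-commutative rational identity testing. FOCS 2016.

[GK] V. Guruswami, S. Kopparty. Explicit subspace designs. *Combinatorica* 36 (2016).

[GOR] R. Gurjar, T. Oki, R. Raj. Fractional linear matroid matching is in quasi-NC. ESA 2024.

[GRX] V. Guruswami, N. Resch, C. Xing. Lossless dimension expanders via linearized polynomials and subspace designs. *Combinatorica* 41 (2021).

[GT] R. Gurjar, T. Thierauf. Linear matroid intersection is in quasi-NC. STOC 2017.

[HD] Hitting sets from derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436, 2026.

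[HW] P. Hrubeš, A. Wigderson. Non-commutative arithmetic circuits with division. *Theory Comput.* 11 (2015).

[IQS1] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam. Non-commutative Edmonds' problem and matrix semi-invariants. *Comput. Complexity* 26 (2017).

[IQS2] G. Ivanyos, Y. Qiao, K. V. Subrahmanyam. Constructive non-commutative rank computation is in deterministic polynomial time. *Comput. Complexity* 27 (2018).

[JR] U. Jezernik, M. Reineke. Optimality of finite field dimension expanders. arXiv:2610.32394, 2026.

[KR] T. Kiran, B. S. Rajan. STBC-schemes with nonvanishing determinant for certain number of transmit antennas. *IEEE Trans. Inform. Theory* 51 (2005).

[Lu] Z. Lu. Explicit matrix hitting points for noncommutative algebraic branching programs. arXiv:2610.37677, 2026.

[LZ] A. Lubotzky, E. Zelmanov. Dimension expanders. *J. Algebra* 319 (2008).

[OAI] OpenAI. One rational matrix hitting point for noncommutative formulas. Math Release preprint, September 2026.

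[Re] M. Reineke. Dimension expanders via quiver representations. *J. Comb. Algebra* 8 (2024).

[Sh] V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Math. Comp.* 54 (1990).
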